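# The counting bound is the threshold for random jigsaw puzzles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colour the edges of an $n\times n$ grid at random with $q$ colours, and cut the grid into tiles. We prove that the threshold for recovering the colouring from the shuffled tiles is $n/\sqrt{\mathrm e}$, or $2n/\sqrt{\mathrm e}$ if tiles may be rotated, up to an additive error $n^{o(1)}$. This proves conjectures of Balister, Bollobás and Narayanan and of Martinsson. In every dimension $d\ge3$ we locate the threshold to within $n^{-1+o(1)}$, which gives two-point concentration.

## 1. Introduction

Fix $d\ge2$. Let $\Lambda=[n]^d$ and $N=n^d$, and call the points of $\Lambda$ *positions*. A *side* is a pair $(x,u)$ with $x\in\Lambda$ and $u\in\{\pm e_1,\dots,\pm e_d\}$. The sides $(x,u)$ and $(x+u,-u)$ form an *edge* of the grid. There are $E=d(N-n^{d-1})$ edges.

Let $\iota$ be any involution of $[q]$. A *jigsaw* is a colouring $J$ of the sides by $[q]$ in which $\iota$ exchanges the two colours on every edge. There are $q^{2dN-E}$ jigsaws.

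Let $G$ be the trivial group or, when $d=2$, possibly the group of four rotations. Put $g=|G|$. The *tile* at $x$ is the function $J(x,\cdot)$, considered up to $G$. The *deck* is the multiset of the $N$ tiles. A jigsaw is *reconstructible* if every jigsaw with the same deck is obtained from it by a global rotation in $G$.

**Previous results.** Mossel and Ross [5] asked when a uniformly random planar jigsaw is reconstructible with high probability. Bordenave, Feige and Mossel [2] and Nenadov, Pfister and Steger [7] showed that $q\ge n^{1+\varepsilon}$ suffices. The best known results are the following.

* Without rotations, Balister, Bollobás and Narayanan [1] proved non-reconstructibility for $2\le q\le n/\sqrt{\mathrm e}$ and reconstructibility for $q\ge Cn$. They remarked that their method should reach any $C>1$ but breaks down there. They conjectured that the threshold is $n/\sqrt{\mathrm e}$ [1, Conjecture 1.3], and asked whether it is $n/\mathrm e^{1/d}$ in dimension $d\ge3$.
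* With rotations, Martinsson [4] proved non-reconstructibility for $2\le q\le2n/\sqrt{\mathrm e}$ and reconstructibility for $q\ge(2+\varepsilon)n$. He conjectured a sharp threshold at $2n/\sqrt{\mathrm e}+o(n)$.

The problem is recorded as open in the recent paper [3]. We prove both conjectures and answer the higher-dimensional question, in each case with a much smaller error term. Put
$$\beta=(g/\mathrm e)^{1/d},\qquad q_0=\beta n+\beta\log(\beta n).$$

**Theorem 1.** *Fix $0<\gamma<1/2$. Let $w=n^{\gamma}$ if $d=2$, and $w=n^{-1+\gamma}$ if $d\ge3$. As $n\to\infty$, the probability that a uniformly random jigsaw is reconstructible tends to*
$$\begin{cases}0&\text{if }2\le q\le q_0-w,\\ 1&\text{if }q\ge q_0+w.\end{cases}$$

For $d\ge3$, at most one value of $q$ is left undecided. For $d=2$, the theorem does not determine the logarithmic second-order term, which is the subject of [1, Conjecture 6.1].

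**Method.** For random pictures, Narayanan and Yap [6] showed that the bound obtained by counting decks is sharp. They did so by a Peierls argument over the interfaces of a wrong assembly, pricing each interface with a constraint graph. We follow that plan. For jigsaws, arguments confined to a small window lose a factor $\sqrt{\mathrm e}$, as explained in [4]. We therefore sum over all interfaces of a complete assembly at once.

The constraint graph comes from [2], and we use it in the form given in [4]. The two reductions in Lemma 3 are adapted from [4]. Our use of a random order is in the spirit of [8].

**Conventions.** The constants $C,\eta>0$ depend only on $d$ and may change from line to line. All $o(\cdot)$ terms are uniform in the objects being counted. We use the standard fact that a graph of bounded degree has at most $C^m$ connected $m$-vertex sets containing a given vertex. Set
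$$\lambda=\lceil\log n\rceil,\quad L_0=\lceil \mathrm e^{\lambda^{1/2}}\rceil,\quad K=\lceil \mathrm e^{\lambda^{3/4}}\rceil,\quad M=\lambda^{1/8},\quad\kappa=\max(1,d-2).$$
Note that $K^M=n^{o(1)}$.

## 2. The counting bound and the main reduction

### 2.1 The 0-statement

Define $q_1$ by $q_1^E=g^NN!$. Stirling's formula gives
$$\log q_1=\frac n{n-1}\log(\beta n)+O(\lambda/N),$$
so $q_1=q_0+O(\lambda^2/n)=q_0+o(w)$. Also $Ew/n=\Theta(n^{\kappa+\gamma})$.

The number $\tau$ of possible tiles is $q^{2d}$ if $g=1$, and $(q^4+q^2+2q)/4$ if $g=4$. Each deck comes from at most $g$ reconstructible jigsaws. So the probability of reconstructibility is at most
$$g\,\frac{(\tau+N)^N}{N!}\,q^{E-2dN}.$$
For $2\le q\le n/10$, this is at most $g(\mathrm e q^d/N+\mathrm e/q^d)^N=o(1)$. For $q\ge n/10$ we have $\tau+N=(1+O(1/N))q^{2d}/g$, so the bound is $O((q/q_1)^E)$. This is $o(1)$ when $q\le q_0-w$, which proves the 0-statement.

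From now on $q\ge n/2$. This covers the 1-statement, since $\beta>1/2$.

### 2.2 Assemblies

An *assembly* is a permutation of the sides of the form $\pi(x,u)=(\varphi(x),r_xu)$, where $\varphi$ permutes $\Lambda$ and $r_x\in G$. We label tiles by their original positions, so $\pi$ places tile $\varphi(x)$ at position $x$. There are $g^NN!$ assemblies. Two jigsaws $J,J'$ have the same deck exactly when $J'=J\circ\pi$ for some assembly $\pi$.

The *constraint graph* of $\pi$ is a multigraph on the sides. Its *new* edges are the grid edges. Its *old* edges are the pairs $\{h,h'\}$ for which $\{\pi h,\pi h'\}$ is a grid edge. Its components are alternating paths and cycles. The word *cycle* will always mean such a component. The *length* $|Z|$ of a cycle $Z$ is its number of new edges.

A grid edge is *intact* if it lies on a cycle of length one, and *broken* otherwise. Write

* $p=p(\pi)$ for the number of intact edges;
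* $b=b(\pi)=E-p$ for the number of broken edges;
* $c=c(\pi)$ for the number of cycles of length at least two.

Then $c\le b/2$ and $b(\pi^{-1})=b(\pi)$.

The constraint graph has $2dN-2E+p+c$ components. Requiring both $J$ and $J\circ\pi$ to be jigsaws leaves one free colour per component. Hence, for a random jigsaw $J$,
$$\mathbb P(J\circ\pi\text{ is a jigsaw})=q^{p+c-E}=q^{c-b}.\tag{1}$$

Associate with $x$ the rigid motion $\mu_x(z)=\varphi(x)+r_x(z-x)$. Since $G$ acts freely on directions, an edge $xx'$ is intact exactly when $\mu_x=\mu_{x'}$. Thus $b=0$ only for global rotations, and no unit square contains exactly one broken edge.

Call two broken edges adjacent if they lie in a common unit square. The resulting components are the *contours* of $\pi$. A *star* is the set of $2d$ edges at an interior position.

**Lemma 2.** *For large $n$, a contour with $m\le2d$ edges is either a star, or touches $j\ge\max(1,2d-m)$ faces of $\Lambda$, no two of them opposite.*

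*Proof.* The contour $\Gamma$ has bounded diameter, so it does not touch opposite faces. Suppose it misses the face with outward normal $u$. An edge of $\Gamma$ with an endpoint maximising $x\cdot u$ must be parallel to $u$. Otherwise, translating it by $u$ sweeps out a square with exactly one edge in $\Gamma$.

Thus $\Gamma$ has an edge parallel to each axis. If it misses both faces normal to $u$, its edges perpendicular to $u$ lie strictly between its extreme heights in direction $u$. It therefore has two edges parallel to $u$, at different heights. So $m\ge2d-j$.

If $j=0$, there are exactly two edges per axis. Let $\{x,x+u\}$ be the highest edge in direction $u$. For each $u'\perp u$, the square spanned at $x$ by $u,u'$ contains a second edge of $\Gamma$, which can only be $\{x,x+u'\}$. Repeating the argument in direction $u'$ shows that $\Gamma$ is the star at $x$. ∎

A *cube* is a nonempty intersection of $\Lambda$ with a translate of $[K]^d$. The *excess* of a set $F$ of grid edges is $|F|$ minus the number of components of the constraint graph that meet $F$. Call $\pi$ *admissible* if $b>0$ and the following hold.

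* **(A0)** Neither $\pi$ nor $\pi^{-1}$ has a contour that is a star.
* **(A1)** If $d=2$, at most $25n$ positions have two sides in the same component.
* **(A2)** The union of the edge sets of any two cubes has excess at most $2d$.
* **(A3)** At most $n^{d-2}K^{5d}$ cubes have an edge set of excess at least two.

Admissibility does not depend on $q$.

**Lemma 3.** *The probability that $J$ is not reconstructible is at most*
$$o(1)+\sum_{\pi\text{ admissible}}q^{c-b}.$$

*Proof.* Call the orbits of $\iota$ *classes*. Call a jigsaw *typical* if (A1)–(A3) hold with classes in place of components.

Distinct edges have independent classes, and each class has probability at most $4/n$. So the count in (A1) has mean at most $24n$ and variance $O(n)$. A set of $O(K^d)$ edges has class excess at least $k$ with probability at most $(CK^{2d}/n)^k$. There are $O(N)$ cubes, so a union bound gives (A2) and Markov's inequality gives (A3). Thus $J$ is typical with probability $1-o(1)$.

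Suppose $J$ is typical and not reconstructible, but every typical jigsaw with its deck is a global rotation of $J$. That deck comes from at most $g$ typical jigsaws and from at least one atypical jigsaw. Hence such $J$ have total probability at most $g\,\mathbb P(J\text{ is atypical})=o(1)$.

It remains to consider those $J$ that share their deck with a typical $J'$ that is not a global rotation of $J$. Choose $\pi$ with $J'=J\circ\pi$ and $b(\pi)$ minimal. Then $b>0$. The class of $J'$ is constant on each component, so (A1)–(A3) hold.

Suppose the star at $x$ is a contour. The edges $\{x+u,x+u+u'\}$ with $u\perp u'$ are then intact, so all neighbours of $x$ have the same motion $\mu$. The tile $\mu(x)$ fits these neighbours, so up to $G$ it is a copy of the tile now at $x$. All edges at its current position are broken, because the sides it originally touched now face $x$. Exchange the two tiles, or re-rotate the tile if they coincide. This preserves $J'$ and makes the edges at $x$ intact, without breaking an intact edge. That contradicts minimality.

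The same argument applies to $\pi^{-1}$. So $\pi$ is admissible, and (1) finishes the proof. ∎

We prove two estimates.

**Proposition 4.** *There is $\varepsilon=\varepsilon(d)>0$ such that, for $q\ge n/2$,*
$$\sum_{\pi\text{ admissible},\ b\le\varepsilon N}q^{c-b}=o(1).$$

**Proposition 5.** *For this $\varepsilon$ and real $q=(1+o(1))\beta n$,*
$$\sum_{\pi\text{ admissible},\ b>\varepsilon N}q^{c-b}\le(q_1/q)^E\exp(n^{\kappa+o(1)}).$$

These imply the 1-statement. The sum in Lemma 3 decreases with $q$, and at $q=q_0+w$ we have $(q_1/q)^E=\exp(-\Theta(n^{\kappa+\gamma}))$.

## 3. Few broken edges: proof of Proposition 4

Fix $1\le b\le N$. Put $y=(N/b)^{1/d}\in[1,n]$ and $\alpha=d/(2d+1)<1/2$. We first choose the set $\Gamma$ of broken edges of $\pi^{-1}$, and then choose $\pi$.

**Choosing $\Gamma$.** The number $N_m$ of possible non-star contours with $m$ edges satisfies
$$N_m\le C_1^mn^{\min(d,\alpha m)}$$
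for a constant $C_1$. For $m\ge2d+1$, this is the standard bound on connected sets. For $m\le2d$, Lemma 2 leaves $O(n^{d-j})$ locations, and
$$d-j\le\min(d-1,m-d)\le(m-1)/2\le\alpha m.$$

With $\zeta=y^{-\alpha}/(2C_1)$, we get $\sum_mN_m\zeta^m\le(n/y)^d=b$. The number of choices for $\Gamma$ is therefore at most
$$\zeta^{-b}\prod_m(1+\zeta^m)^{N_m}\le C^by^{\alpha b}.\tag{2}$$

Call a tile *loose* if it is a corner of $\Lambda$ or an endpoint of an edge of $\Gamma$. There are at most $Cb$ loose tiles. If a position has $d$ mutually perpendicular sides that lie on no intact edge, its tile is loose.

**Choosing $\pi$.** We claim that, for each $\Gamma$, the admissible assemblies with this $\Gamma$ satisfy
$$\sum_\pi q^{c-b}\le N^2C^by^{-b/2}.\tag{3}$$

By averaging, each $\pi$ has a position $z$ such that at most $2db/n$ endpoints of broken edges share a coordinate with $z$. Specify $z$, its tile and the rotation of that tile, in at most $gN^2$ ways. Fill the other positions in order of $\ell^1$-distance from $z$, breaking ties in a fixed way.

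The *back edges* of $x$ are those joining it to earlier positions. If $x$ shares no coordinate with $z$, it has $d$ mutually perpendicular back edges. The earlier placements and $\Gamma$ determine which back edges are intact. If one is intact, the placement at $x$ is forced.

At most $b$ positions $x\ne z$ are not forced. Give each of them the first of the following types that applies.

1. *Exceptional:* $x$ shares a coordinate with $z$. These positions contribute at most $(gN)^{2db/n}\le C^b$ choices in total.

2. *Pinned:* either the alternating path leaving $x$ along some back edge visits only earlier positions until it returns to $x$ along an old edge, or $\varphi(x)$ is within distance two of $\varphi(x')$ for an earlier neighbour $x'$. Given the earlier placements, there are $O(1)$ choices at $x$.

3. *Loop:* $x$ is the last position of a cycle. Since $x$ is not pinned, this cycle leaves along one back edge and first returns along another. Without rotations, all new edges of a cycle are parallel, so this requires $g=4$ and $d=2$. The rest of the cycle joins two sides of $x$ through earlier positions, beginning and ending with old edges. A tile is not its own neighbour, so the cycle has length at least three.

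   If the length is three, we use the bound of $Cb$ loose tiles. If it is at least four, we use a bound of $Cn$ choices. Indeed, the earlier placements determine which unused tiles have two sides joined in this way. By (A1), there are at most $25n$ of them whenever an admissible completion exists.

4. *Free:* all remaining cases. The tile is loose, so there are at most $Cb$ choices.

Specify the sequence of types, distinguishing the two kinds of loop, in at most $C^b$ ways. Suppose there are $f$ free positions, $l_3$ loop positions with cycle length three, and $l_4$ other loop positions. Then there are at most $C^bb^{f+l_3}n^{l_4}$ assemblies with these data. Each satisfies
$$c+l_4\le b/2,\qquad c+df+2l_3+l_4\le b.\tag{4}$$
The first inequality holds because cycles are disjoint. For the second, count the following distinct broken edges:

* for each of the $c$ cycles, one of its edges at its last position;
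* the $d$ back edges of each free position;
* the second back edge of each loop position;
* the third edge of each loop cycle of length three.

To see that the last kind is distinct from the others, note that the two tiles on such an edge are both original neighbours of the loop position's tile. So the later endpoint of the edge is forced, exceptional or pinned.

Now use (4), $b=(n/y)^d$ and $y\le n$, recalling that $l_3=0$ unless $d=2$:
$$q^{c-b}b^{f+l_3}n^{l_4}\le2^bn^{-(b-c-df-2l_3-l_4)}y^{-df-2l_3}\le2^by^{-(b-c-l_4)}\le2^by^{-b/2}.$$
This proves (3).

**Summing.** By (2) and (3), a given $b$ contributes at most $N^2(Cy^{-1/(4d+2)})^b$. Choose $\varepsilon$ so that the bracket is at most $1/2$ for $b\le\varepsilon N$. The terms with $b>\sqrt N$ then sum to $o(1)$. For $b\le\sqrt N$ we have $y\ge\sqrt n$, so the terms with $b_0\le b\le\sqrt N$ also sum to $o(1)$ if $b_0$ is a large constant.

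For $b<b_0$, fill the positions in lexicographic order instead. At most $b+1$ positions are not forced, and each receives a loose tile. So there are $O(1)$ assemblies for each $\Gamma$. By (2), their total contribution is $O(n^{\alpha b}q^{-b/2})=o(1)$. ∎

## 4. Long cycles

From now on, $\pi$ is a uniformly random assembly. We reveal it through queries of two kinds: which tile is at a given position, and where a given tile is placed. Each query also reveals the rotation. These queries let us follow alternating paths.

After any adaptive sequence of queries, the rest of $\pi$ is uniform. In particular:

> **(R)** If $r$ positions are unrevealed, a specified side of an unrevealed position receives a specified side of a specified tile with conditional probability at most $1/r$.

Put $\delta=\varepsilon/(4d)$. Given $V\subset\Lambda$, call a cycle $Z$ *fresh* if $L_0\le|Z|\le N/n$ and at most $|Z|/\sqrt\lambda$ of its sides are at positions in $V$.

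**Lemma 6.** *Suppose $N-|V|\ge\delta N$, and condition on any restriction of $\pi$ to $V$. The number $T$ of fresh cycles satisfies*
$$\mathbb P(T=t)\le t^{-(1-o(1))t}\qquad(t\ge n).$$
*Consequently, $\mathbb E\,n^{(1+o(1))T}\le\exp(n^{1+o(1)})$.*

*Proof.* The consequence follows from $T\le dN$ and the inequality $(x/t)^t\le \mathrm e^x$. For the main bound, we may assume $n\le t\le dN/L_0$.

Put $\xi=\lambda^{-1/4}$. Call a fresh cycle $Z$ *crowded* if there is a fresh cycle $Z'$ with $|Z'|\le|Z|$ such that at least $\xi|Z|$ sides of $Z$ share their position with a different side belonging to $Z'$. We allow $Z'=Z$, and call $Z'$ a *partner* of $Z$.

**Case 1: at least $t/\lambda$ fresh cycles are crowded.** Choose crowded cycles of total length $m\in[t\lambda^2,t\lambda^2+N/n]$, and add a partner of each. The resulting family has total length at most $2m$. Its set $A^+$ of positions has size between $m/d$ and $4m$. At least $\xi m/(2d)$ of these positions carry two or more sides of the family.

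The new edges of the family form a simple graph on $A^+$ without isolated vertices. Every position carrying two or more sides lies in a component with at least three vertices. Hence the graph has at most $|A^+|/2-\xi m/(12d)$ components.

Let $A=A^+\setminus V$ and $v=|A|$. We have deleted at most $2m/\sqrt\lambda=o(\xi m)$ vertices, each of degree at most $2d$. So $A$ has at most $\theta v$ components in the grid, where $\theta=1/2-\xi/(50d)$. Using old edges, the same holds for $\varphi(A)$. Moreover,
$$t\lambda^2/(2d)\le v\le N/\sqrt{L_0}.$$

The number of $v$-subsets of $\Lambda$ with at most $\theta v$ components is at most
$$C^v\sum_{j\le\theta v}\binom Nj\le(\mathrm eC)^v(N/v)^{\theta v}.$$
For given $v$-sets $A\subset\Lambda\setminus V$ and $A'$, we have $\mathbb P(\varphi(A)=A')\le(v/(\delta N))^v$. Case 1 therefore has probability at most
$$\sum_v\bigl(C(v/N)^{\xi/(25d)}\bigr)^v\le\sum_{v\ge t\lambda^2/(2d)}2^{-v}\le t^{-t}.$$
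Here we used $\xi\log L_0\to\infty$ and $\log t=O(\lambda)$.

**Case 2: fewer than $t/\lambda$ fresh cycles are crowded.** Fix such a $\pi$. Discard each fresh cycle independently with probability $\lambda^{-1/(10d)}$, and call the others *survivors*.

Call a side of a fresh cycle $Z$ *private* if its position

* lies outside $V$,
* carries no other side of $Z$, and
* carries no side of a survivor $Z'\ne Z$ with $|Z'|\le|Z|$.

If $Z$ is not crowded, at least $|Z|$ of its $2|Z|$ sides satisfy the first two conditions. Each of these is private with probability at least $\lambda^{-1/5}$. Each such event is independent of all but $O(\xi|Z|)$ of the others. By Chebyshev's inequality, $Z$ has at least $|Z|/\lambda$ private sides with probability $1-O(\lambda^{-1/20})$.

Similarly, each position outside $V$ lies on no survivor with probability at least $\lambda^{-1/5}$. Each such event is independent of all but $O(N/n)$ of the others. So with probability $1-o(1)$, at least $N/\lambda$ positions outside $V$ lie on no survivor.

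Consequently, some outcome has this last property and has $t'=(1-o(1))t$ survivors $Z$ with at least $|Z|/\lambda$ private sides each. Here $t'$ can be taken to depend only on $t$ and $n$.

Call a set of $t'$ pairs $(h_i,\ell_i)$ a *witness* if:

* the sides $h_i$ lie on distinct cycles $Z_i$ of lengths $\ell_i$;
* the position of $h_i$ lies outside $V$ and carries no other side of any $Z_j$ with $\ell_j\le\ell_i$;
* at least $N/\lambda$ positions outside $V$ lie on none of the $Z_i$.

Let $W$ be the sum of $\prod_i\ell_i^{-1}$ over all witnesses. Choosing one private side from each of our $t'$ survivors shows that $W\ge\lambda^{-t'}$ in Case 2.

We now bound the probability that a fixed set of pairs is a witness. Process the pairs in nondecreasing order of $\ell_i$. Start at the side across the new edge from $h_i$, and follow the alternating path away from $h_i$. Its $\ell_i$-th old edge identifies the tile side that must be placed at $h_i$. For a witness, the position of $h_i$ is still unrevealed at this moment, and so are at least $N/\lambda$ other positions. By (R), the probability is at most $(\lambda/N)^{t'}$. Thus
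$$\mathbb EW\le\frac1{t'!}\Bigl(2dN\sum_{\ell\le dN}\frac1\ell\cdot\frac\lambda N\Bigr)^{t'}\le\frac{(C\lambda^2)^{t'}}{t'!}.$$
By Markov's inequality, Case 2 has probability at most $(C\lambda^3)^{t'}/t'!=t^{-(1-o(1))t}$. ∎

## 5. Many broken edges: proof of Proposition 5

Let $\mathcal A$ be the set of admissible assemblies with $b>\varepsilon N$. Since there are $q_1^E$ assemblies, we must prove
$$\mathbb E\bigl[q^{p+c}\mathbf 1_{\mathcal A}\bigr]\le\exp(n^{\kappa+o(1)}).\tag{5}$$

Each cycle contributes a factor $q$. Closing a cycle determines a tile, which costs a factor of about $q^{-d}$, but one tile may close several cycles. We choose an order of exposure in which the cost exceeds the gain.

### 5.1 Schemes

A *scheme* consists of three random choices, made independently of $\pi$:

* a uniform $L\in\{L_0\lambda^i:0\le i<\lceil\sqrt\lambda\rceil\}$;
* the partition of $\Lambda$ into cubes, called *blocks*, given by a uniform translate of the tiling of $\mathbb Z^d$ by copies of $[K]^d$;
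* a uniform ordering of the blocks.

Note that $L=K^{o(1)}$.

Fix $\pi\in\mathcal A$ and a scheme. A cycle is *short* if its length is at most $L$, *long* if its length exceeds $\lambda L$, and *medium* otherwise. Intact edges count as short cycles.

A block is *bad* if its edge set has excess at least two. By (A3), bad blocks contain at most $D=dn^{d-2}K^{6d}=n^{d-2+o(1)}$ edges in total. A short cycle is *kept* if each of its new edges lies inside a block that is not bad. Let $c_1$ be the number of kept cycles of length at least two, and let $c_2$ be the number of long cycles.

The *top edges* of a kept cycle are its new edges in the last block it visits. Every kept cycle has one or two top edges, and in each block at most one cycle has two. Let $Y$ be the set of all top edges. Call a block *active* if it contains an edge of $Y$, and let $a$ be the number of active blocks.

Deleting the top edges of a kept cycle leaves one or two alternating paths, called *arcs*. An arc begins and ends with old edges. Its two end sides lie in the cycle's last block, and all its other sides lie in earlier blocks.

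Let $H$ be the multigraph on $\Lambda$ with one edge joining the end positions of each arc. For a cycle with one top edge, this edge of $H$ has the same endpoints as the top edge. Let $\rho$ be the *rank* of $H$, that is, the number of edges in a spanning forest. Define
$$\Delta=d\rho-\#\{\text{kept cycles}\}.$$

For a set $F$ of grid edges, let $\partial(F)$ count the pairs $(x,e)$ in which $x$ is an endpoint of an edge of $F$, and $e\notin F$ is an edge of $\mathbb Z^d$ at $x$.

**Lemma 7.** *We have $\Delta\ge(d-1)a$ and $\partial(Y)\le C\Delta$.*

*Proof.* Let $F$ be a connected set of grid edges spanning $v\ge2$ vertices. Then
$$d(v-1)-|F|=\partial(F)/2-d.$$
Every axis-parallel line meeting these vertices contributes at least two to $\partial(F)$. Thus $\partial(F)\ge4d-2\ge3d$, and $\partial(F)\ge6d-4\ge4d$ if $v\ge3$.

Summing over components, any set $F$ of grid edges of rank $r$ satisfies
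$$dr-|F|\ge\partial(F)/6,\qquad dr-|F|\ge\begin{cases}d-1&\text{if }r=1,\\ d&\text{if }r\ge2.\end{cases}\tag{6}$$

Consider an active block $B$ and its contribution $\Delta_B$ to $\Delta$. If no cycle has two top edges in $B$, then (6) gives both claims for $B$.

Otherwise, let $F$ consist of the top edges in $B$ of the other cycles, and let $r$ be its rank. If the two additional arcs increase the rank, then $\Delta_B\ge dr-|F|+d-1$.

If they do not increase the rank, then $\Delta_B=dr-|F|-1$, and the ends of each arc are equal or connected in $F$. Replacing the arcs by paths in $F$ gives a closed walk in the grid that uses each of the two top edges exactly once. The grid has girth four, so $|F|\ge2$ and hence $r\ge2$.

In both cases, (6) gives $\Delta_B\ge d-1$. The contribution of $B$ to $\partial(Y)$ is at most $\partial(F)+8d\le6(\Delta_B+1)+8d\le C\Delta_B$. ∎

**Lemma 8.** *Fix $\pi\in\mathcal A$, $L$ and the partition. With probability at least $\eta$ over the ordering of the blocks, $c_1\le C\Delta$.*

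*Proof.* The kept cycles do not depend on the ordering. Let $e$ be a broken edge on a kept cycle, and let $B$ be its block. Say that an edge of $\mathbb Z^d$ is *near* $e$ if it lies within $\ell^\infty$-distance $5d$ of the midpoint of $e$. Call $e$ *marked* if the edges near it include both a broken edge in $Y$ and an edge outside $Y$. We claim that
$$\mathbb P(e\in Y)\le2\,\mathbb P(e\text{ is marked}).\tag{7}$$

This is immediate if some edge near $e$ is not on a kept cycle. Otherwise all edges near $e$ lie inside $B$. By (A0) and Lemma 2, the contour of $e$ then has at least $2d+1$ edges. Choose $2d+1$ distinct broken edges $f_0=e,f_1,\dots,f_{2d}$ near $e$.

Let $S_i$ be the set of blocks other than $B$ visited by the cycle through $f_i$, and put $S=\bigcup_iS_i$. Then $f_i\in Y$ exactly when $B$ comes after every block of $S_i$.

The set $S$ is nonempty. Otherwise all these cycles would lie in $B$, and since each has length at least two, $B$ would be bad. Also, no block $B'$ belongs to every $S_i$. Otherwise the edges inside $B$ and $B'$ would have excess at least $2d+1$, contrary to (A2).

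It follows that if $B$ is second last in $S\cup\{B\}$, then some but not all of the $f_i$ belong to $Y$, so $e$ is marked. If $e\in Y$ and $e$ is not marked, then $B$ is last in $S\cup\{B\}$. Being last and being second last are equally likely, which proves (7).

Every kept cycle has an edge in $Y$. Summing (7), the expected number of marked edges is at least $c_1/2$. Their number is always at most $Cc_1$, because $Y$ contains at most $2c_1$ broken edges. So with probability at least $\eta$ there are at least $c_1/4$ marked edges.

Within bounded distance of each marked edge there is a pair counted by $\partial(Y)$. Lemma 7 completes the proof. ∎

Say that a scheme *suits* $\pi$ if:

* **(S1)** there are at most $c\lambda^{-1/4}$ medium cycles;
* **(S2)** at most $p/\sqrt K+D$ intact edges, and at most $c/\sqrt K+D$ other short cycles, are not kept;
* **(S3)** $c_1\le C\Delta$.

A given cycle is medium with probability at most $\lambda^{-1/2}$. A given edge crosses between blocks with probability $1/K$. By Markov's inequality, (S1) and (S2) hold with probability $1-o(1)$. With Lemma 8, a random scheme therefore suits each $\pi\in\mathcal A$ with probability at least $\eta/2$.

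By averaging, it suffices to prove (5) for each fixed scheme, with $\mathcal A$ restricted to the assemblies that it suits. Fix a scheme and such an assembly $\pi$.

### 5.2 Certificates

Let $I$ be the set of kept intact edges. Call its connected components *pieces*. By Lemma 7 and (S3),
$$\partial(I)\le\partial(Y)+4c_1\le C\Delta.$$
A piece is *large* if it has at least $M$ vertices. Let $X$ be the set of vertices in large pieces, and put $s=|X|$.

A large piece meets at least $M^{1/d}$ axis-parallel lines, so it contributes at least $M^{1/d}$ to $\partial(I)$. There are thus $o(\Delta)$ large pieces. The other pieces have $O(M\Delta)$ vertices in total.

In each component of $H$, declare the vertices in $X$ to be *roots*. If there are none, choose one root arbitrarily. Choose a spanning forest of $H$ in which each tree contains exactly one root. Let $k$ be the number of non-roots. Each non-root lies in a piece that is not large, or is an endpoint of a broken top edge. Hence
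$$\rho\le s+k,\qquad k=O(M\Delta).$$

Conditions (S1)–(S3) give $c\le c_1+c_2+o(\Delta+c_2)+2D$. Since $|I|\le ds+O(M\Delta)$, condition (S2) also gives $p\le|I|+o(\Delta+s/\lambda)+2D$. Finally, $|I|+c_1=d\rho-\Delta$. Therefore
$$p+c\le d(s+k)-\Delta+(1+o(1))c_2+o(\Delta+s/\lambda)+4D.\tag{8}$$

Every broken edge has an endpoint outside $X$ or contributes to $\partial(I)$. So
$$\varepsilon N\le2d(N-s)+C\Delta.\tag{9}$$

The *certificate* of $\pi$ records the numbers $a,\Delta,s,k$ and the following data:

1. the active blocks;
2. the large pieces, and the restriction of $\pi$ to $X$;
3. the non-roots and, for each, the two end sides and the number of old edges of the arc joining it to its parent.

For given $a,\Delta,s,k$, the number of certificates is at most
$$\frac{N^a}{a!}\,n^{o(\Delta)}.\tag{10}$$
The first factor counts the choices of active blocks. These blocks contain at most $2d\Delta K^d$ sides. The number of sets of at most $m=O(M\Delta)$ of these sides is at most
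$$K^{dm}(1+K^{-d})^{2d\Delta K^d}=n^{o(\Delta)}.$$
This covers the choice of the non-roots. It also covers the large pieces, which are determined by their $O(\Delta)$ sides counted in $\partial(I)$. The restriction of $\pi$ to a piece is a single rigid motion, so there are $(gN)^{o(\Delta)}$ choices on $X$. The arc data have $(CK^dL)^k=n^{o(\Delta)}$ choices. This proves (10).

### 5.3 The probability of a certificate

Fix a certificate that arises in this way. Test a uniformly random assembly against it as follows.

First reveal $X$ and check the recorded restriction. Then process the non-roots in block order, with parents before children within each block. For a non-root $x$, reveal its parent if necessary, and follow the alternating path from the recorded side of the parent. The last of the recorded number of old edges identifies a tile side. Check that $x$ is still unrevealed. Then reveal $x$, and check that its recorded side receives this tile side. The test fails if any check fails or a path ends too early.

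An assembly with this certificate passes the test. Indeed, the interior of an arc lies in blocks strictly earlier than its ends. The ends of previously processed arcs are roots or previously processed vertices. So no non-root is revealed before its turn.

The first check succeeds with probability
$$\frac{(N-s)!}{g^sN!}\le\Bigl(\frac{\mathrm e}{gN}\Bigr)^s\Bigl(1-\frac sN\Bigr)^{N-s}\le(\beta n)^{-ds}\,\mathrm e^{-s(N-s)/N}.$$
Here we used that $m!(\mathrm e/m)^m$ increases with $m$.

Each arc reveals at most $2L$ positions. If $k\le(N-s)/(4L)$, then at least $(N-s)/2$ positions remain unrevealed throughout. Otherwise, we use the fact that passing requires at least $j$ unrevealed positions when $j$ non-roots remain, together with $k!\ge(k/\mathrm e)^k$. In either case, (R) bounds the conditional probability of passing the remaining checks by $(CL/(N-s))^k$.

Since $q=(1+o(1))\beta n$, we obtain
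$$q^{d(s+k)}\,\mathbb P(\text{pass})\le \mathrm e^{o(s)-s(N-s)/N}(CL)^k\Bigl(\frac N{N-s}\Bigr)^k\le \mathrm e^{-\delta s/2}\,n^{o(\Delta)}.\tag{11}$$
The last inequality is immediate if $N-s\ge\delta N$, because $(CL)^k=n^{o(\Delta)}$. Otherwise (9) gives $N=O(\Delta)$. Since $k\le N-s$, we have $(N/(N-s))^k\le \mathrm e^N$, and every factor $\mathrm e^{O(N)}$ is then $n^{o(\Delta)}$.

### 5.4 Completing the sum

Condition on any passing outcome of the test, and let $V$ be the revealed set. Then $X\subset V$ and $|V\setminus X|\le2Lk$, and $\pi$ is uniform outside $V$. We bound $c_2$ for assemblies having the given certificate.

If $N-|V|<\delta N$, then (9) gives $N=O(LM\Delta)$. Hence $c_2\le dN/(\lambda L)=o(\Delta)$.

Suppose instead that $N-|V|\ge\delta N$. At most $\partial(I)+4dLk=O(LM\Delta)$ sides at $V$ lie on broken edges. A long cycle that is not fresh either has length greater than $N/n$, or contains more than $\sqrt\lambda L$ of these sides. Since $M=o(\sqrt\lambda)$,
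$$c_2\le T+dn+o(\Delta),$$
where $T$ is the number of fresh cycles. Lemma 6 applies to $T$.

In both cases, therefore,
$$\mathbb E\bigl[q^{(1+o(1))c_2}\mathbf 1_{\{\pi\text{ has this certificate}\}}\bigm|\text{pass}\bigr]\le n^{o(\Delta)}\exp(n^{1+o(1)}).$$

Combine this with (8) and (11). The factor $q^{o(s/\lambda)}=\mathrm e^{o(s)}$ is absorbed by $\mathrm e^{-\delta s/2}$, and $q^{4D}\le\exp(n^{d-2+o(1)})$. So each certificate contributes at most
$$n^{-(1-o(1))\Delta}\exp(n^{\kappa+o(1)})$$
to (5).

By (10) and $\Delta\ge(d-1)a$, all certificates with given $a,\Delta,s,k$ together contribute at most
$$\frac{n^{da-(1-o(1))(d-1)a}}{a!}\exp(n^{\kappa+o(1)})=\frac{(n^{1+o(1)})^a}{a!}\exp(n^{\kappa+o(1)})\le\exp(n^{\kappa+o(1)}).$$
There are $O(N^4)$ choices of these four numbers. This proves (5), and with it Proposition 5 and Theorem 1. ∎
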